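\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\renewcommand{\P}{{\mathbf P}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bff}{{\mathbf f}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\begin{document}

\title[Undecidability of the local-global principle]
{Undecidability of the local-global principle for rational varieties over a curve above $\C((t))$}
\author{Claude}
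\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over $\C((t))$, or a finite extension of $\C((s,t))$. For torsors under connected linear groups over $K$, a cohomological pairing accounts for every failure of the Hasse principle. We show that no effective theory of this kind exists for rationally connected varieties.

Every recursively enumerable set of integers is the set of complex parameters at which a certain family of geometrically rational varieties has a $K$-point, although every member has points over all completions and a zero-cycle of degree one. The same holds for smooth forms of degree $d$ in $d^2-c$ variables, with $c$ fixed and $d$ any large power of $2$. Weak approximation at one place, and $R$-equivalence over the completion $\C((x))((y))$, are undecidable on a single geometrically rational variety of dimension $9$.

These results follow from an exact criterion for certain quadric surface bundles: they have a $K$-point if and only if two subsets of a prescribed complex projective variety are joined by a chain of rational curves.
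\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, for instance $\C$, and let $K$ be a field of one of the following two types.

\smallskip
(a) The function field of a smooth, projective, geometrically integral curve $C$ over $k((t))$.

(b) A finite extension of $k((s,t))$, the fraction field of $k[[s,t]]$.
\smallskip

Such a field has cohomological dimension $2$, and its arithmetic has been developed on the model of global fields. Colliot-Th\'el\`ene and Harari \cite{CTH} proved duality theorems for tori in case (a). They deduced that an obstruction of Brauer--Manin type accounts for all failures of the Hasse principle for torsors under connected linear groups, and they described the defect of weak approximation for tori. Izquierdo \cite{Izq} treated case (b). For homogeneous spaces with connected stabilizers the Brauer group is no longer enough, but descent under tori is: see Izquierdo and Lucchini Arteche \cite{ILA}, and Gambardella and Linh \cite{GL}. The pairing of \cite{CTH} uses the closed points of $C$. One can also use all discrete valuations of $K$, and Colliot-Th\'el\`ene, Parimala and Suresh \cite{CPS2} defined reciprocity obstructions for this larger family.

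Over a number field, the corresponding theorems are special cases of Colliot-Th\'el\`ene's conjecture that the Brauer--Manin obstruction governs the rational points of every smooth projective rationally connected variety. This leads to the question: is there an obstruction theory, possibly finer than those above, which governs the Hasse principle and weak approximation for rationally connected varieties over $K$?

We prove that {\it no effective theory can do so, even for geometrically rational varieties, and even if all discrete valuations are used}. In the statements, $x,y\in K$ are the coordinates chosen in \S\ref{fields}. One may take $(x,y)=(t,T/(1+T)^2)$ for $K=k((t))(T)$, and $(x,y)=(s,t)$ for $K=k((s,t))$. We consider smooth projective models of the quadric surface bundles over $\P^m$ given by an equation
\begin{equation}\label{main}
xa^2+yb^2+xyc^2=F(z_0,\dots,z_m),\tag{$*$}
\end{equation}
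where $F$ is a form of even degree. They become rational over $K(\sqrt x)$. The following two theorems are proved in \S\ref{undec}.

\medskip

{\bf Theorem A.} {\it Let $S\subset\Z$ be a recursively enumerable set. There is a form $F_\lambda(z)$ with coefficients in $\Z[\lambda,x,y]$, independent of $K$, such that for every $\lambda\in k$ a smooth projective model $Y_\lambda$ of \eqref{main} has the following properties.

{\rm (i)} It has a point over the completion of $K$ at every discrete valuation.

{\rm (ii)} It has a zero-cycle of degree $1$.

{\rm (iii)} It has a $K$-point if and only if $\lambda\in S$.

Moreover there is an integer $c_S$ such that, for every large enough power $d$ of $2$, there is a form of degree $d$ in $d^2-c_S$ variables, with coefficients in $\Z[\lambda,x,y]$, which for every $\lambda\in k$ defines a smooth Fano hypersurface $X_\lambda$ with the same three properties.}

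\medskip

{\bf Theorem B.} {\it There are a smooth projective geometrically rational variety $Y$ of dimension $9$ over $\overline\Q(x,y)$, a place $v_0$ of $K$ with completion $L=k((x))((y))$, and a computable sequence of points $M_0,M_1,\dots$ of $Y(L)$, algebraic over $\overline\Q(x,y)$, such that no algorithm with input $n$ decides either of the following questions.

{\rm (i)} Does $M_n$ lie in the closure of $Y(K)$ in $Y(L)$?

{\rm (ii)} Is $M_n$ $R$-equivalent to $M_0$ over $L$?

\noindent In case {\rm (a)}, the place $v_0$ is a closed point of $C$.}

\medskip

If $S$ is not recursive, the integers $n$ with $Y_n(K)=\emptyset$ cannot be enumerated. Hence {\it no system of finitely checkable certificates explains all the counterexamples to the Hasse principle in this one family}. If $S=\Z$, the soluble parameters form a set which is neither finite nor cofinite in $k$.

For a smooth hypersurface $X$ of dimension at least $3$ one has $\Br X=\Br K$ \cite[Appendix A]{PV}, so the Brauer group gives no obstruction on $X_\lambda$. Over a number field, smooth Fano hypersurfaces of such dimension are conjectured to satisfy the Hasse principle. Note also that a field of type (a) is $C_2$ \cite{Lang}: forms of degree $d$ in $d^2+1$ variables always have a nontrivial zero. Thus {\it undecidability sets in at a bounded distance from the Tsen--Lang bound}.

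Both theorems come from a geometric statement (Theorem \ref{criterion}). To any closed subset $W\subset\P^m_k$, with two nonempty closed subsets $W_0$ and $W_1$, we attach an explicit equation \eqref{main}. {\it It is soluble over $K$ if and only if a chain of rational curves in $W$ joins $W_0$ to $W_1$.} In one direction the chain is read off the Newton polygon of a solution. In the other we use the local-global principle for quadratic forms of \cite{COP} and \cite{CPS1}. The length of the chain is not bounded in terms of the equation, and a suitable $W$ makes its links perform the steps of a computation.

\medskip

Several ideas are borrowed. Substituting the equations of a variety into an anisotropic form, and then perturbing to a smooth hypersurface, is the device by which Koll\'ar \cite[\S5]{Kol} obtained quartics over $\Q(t)$ with infinitely many $R$-equivalence classes. Iterated anisotropic forms go back to \cite{Lang}. Expressing conditions on valuations through quaternion norm forms and a local-global principle is a standard method in definability theory; see Poonen \cite{Poo} and, for function fields, \cite{BDD} and \cite{Daa}. Hilbert's tenth problem for {\it arbitrary} systems of equations over a field of type (a) was shown to be undecidable by Demeyer \cite{Dem}; see also \cite{BDD}. Those proofs model the integers by points of an elliptic curve, and they do not produce rationally connected varieties.

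We do not know the least dimension in which undecidability occurs. For the Hasse principle it is at most $9$ (Remark \ref{nine}). Our method says nothing about geometrically rational surfaces.

\medskip

{\bf Notation}

For a field $E$, we write $\Omega_E$ for the set of all its discrete valuations of rank one, and $E_v$ for the completion at $v\in\Omega_E$. If $k\subset E$, these valuations are trivial on $k$, since $k^\times$ is divisible. Other valuations may have any rank, and inequalities are read in the divisible hull of the value group. For a vector $\xi=(\xi_i)$ we put $v(\xi)=\min_i v(\xi_i)$.

For a closed subset $W\subset\P^m_k$ and $w,w'\in W(k)$, we write $w\sim w'$ if there are morphisms $\varphi_1,\dots,\varphi_s:\P^1_k\to W$ with $\varphi_1(0)=w$, $\varphi_j(\infty)=\varphi_{j+1}(0)$ and $\varphi_s(\infty)=w'$. This is $R$-equivalence on $W(k)$.

\section{The fields}\label{fields}

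A finite extension of a field of type (a) or (b) is of the same type. We use two known facts about such a field $K$.

\smallskip

(LG) {\it A quadratic form of rank $4$ over $K$ which is isotropic over $K_v$ for all $v\in\Omega_K$ is isotropic over $K$.} In case (b) this is \cite[Thm.~3.1]{COP}. In case (a) it is \cite[Thm.~3.1]{CPS1}, which holds for the function field of a curve over any complete discretely valued field of residue characteristic different from $2$.

\smallskip

(U) {\it Every quadratic form of rank at least $5$ over $K$ is isotropic.} In case (a) this is part of the $C_2$ property. In case (b) it is \cite[Thm.~3.6]{COP}.

\smallskip

We now choose coordinates. Take a regular two-dimensional model of $K$, projective over $k[[t]]$ or $k[[s,t]]$, whose closed fibre is a curve. Let $P$ be a closed point at which the reduced closed fibre is smooth. Let $x_0,y_0$ be regular parameters at $P$, with $x_0$ an equation of this reduced fibre, and put
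$$x=\frac{x_0}{(1+x_0)^2},\qquad y=\frac{y_0}{(1+y_0)^2}.$$
These are again regular parameters, and the completed local ring at $P$ is $k[[x,y]]$. Thus
\begin{equation}\label{incl}
k(x,y)\subset K\subset k((x,y))\subset L:=k((x))((y)).
\end{equation}
The curve $y=0$ through $P$ is finite over the complete base, so its ring is $k[[x]]$. Hence the completion of $K$ at the $y$-adic valuation $v_0$ is $L$. In case (a), $v_0$ is a closed point of $C$. Finally $1-4x=((1-x_0)/(1+x_0))^2$, and similarly for $y$, so that
\begin{equation}\label{squares}
1-4x \text{ and } 1-4y \text{ are squares in } K.
\end{equation}
We use only \eqref{incl}, \eqref{squares} and $K_{v_0}=L$. These also hold for the two examples in the introduction.

\section{The norm form over a valued field}

Consider the quadratic forms
$$N=\langle 1,x,y,xy\rangle,\qquad q=\langle x,y,xy\rangle .$$
The form $N$ is anisotropic over $L$, hence over $K$. It is a Pfister form, so over any field where it is isotropic it is hyperbolic, and then $q$ is isotropic too.

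For $e$ a power of $2$, define a form $N_e$ of degree $e$ in $e^2$ variables by $N_1(\xi)=\xi$ and
$$N_{2e}=N(N_e,N_e,N_e,N_e),$$
with four disjoint sets of variables. A shorter vector is padded with zeros before $N_e$ is applied to it. By (U), the form $N$ takes every value over any finite extension of $K$. It also does so over each $K_v$, as $K^\times$ surjects onto $K_v^\times/K_v^{\times2}$. By induction the same is true of $N_e$.

\begin{defi}
A valued field $(E,v)$ containing $k(x,y)$ is {\it critical} if $v$ is henselian and trivial on $k$, the form $N$ is anisotropic over $E$, and
$$v(x)\ge0,\qquad v(y)\ge0,\qquad h:=v(xy)>0 .$$
The letter $h$ will always have this meaning.
\end{defi}

\begin{lem}\label{crit}
Let $K'/K$ be a finite extension and $v\in\Omega_{K'}$. If $N$ is anisotropic over $K'_v$, then $K'_v$ is critical.
\end{lem}

\begin{proof}
If $v(x)<0$, then $1-4x=-4x(1-1/(4x))$ and \eqref{squares} show that $x$ is a square in $K'_v$. As $-1$ is a square, $N$ would be isotropic. So $v(x)\ge 0$, and likewise $v(y)\ge0$. Suppose $v(x)=v(y)=0$. The reduction of $N$ is then anisotropic, by Hensel's lemma. For a uniformizer $\pi\in K'$, the form $N\perp\pi N$ is therefore anisotropic. This contradicts (U).
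\end{proof}

\begin{lem}\label{bounds}
Let $E$ be critical. The valuation of $N(\xi)$ is the least of the valuations of its four terms. For every power $e$ of $2$ and every $\xi\in E^{e^2}$,
$$e\,v(\xi)\le v(N_e(\xi))\le e\,v(\xi)+(e-1)h .$$
\end{lem}

\begin{proof}
Write $N(\xi)=\sum\alpha_i\xi_i^2$ with $\xi\neq0$, and let the term of index $j$ have least valuation. If $v(N(\xi))$ were larger, we would have $\sum_{i\ne j}\alpha_i\xi_i^2=-\alpha_j\xi_j^2(1+\epsilon)$ with $v(\epsilon)>0$. Since $1+\epsilon$ is a square, $N$ would be isotropic. This proves the first assertion. It gives $2v(\xi)\le v(N(\xi))\le 2v(\xi)+h$, and the second assertion follows by induction.
\end{proof}

\section{The varieties}\label{varieties}

\subsection{Construction}

Let $W\subset\P^m_k$ be closed, and let $W_0,W_1\subset W$ be nonempty closed subsets. Choose finite lists $\bp,\bp_0,\bp_1$ of forms in $k[z_0,\dots,z_m]$ with zero sets $W,W_0,W_1$, all of the same degree $e_0$, a power of $2$. Choose a power $e_1$ of $2$ such that $e_1^2$ exceeds both $m+1$ and the total length of the lists. Put $e=e_0e_1$ and
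\begin{align*}
\bff(z)&=\big(\bp(z),\ y^{8e}\bp_0(z),\ x^{8e}\bp_1(z)\big), & f(z)&=N_{e_1}(\bff(z)),\\
g(z)&=(xy)^eN_{e_1}(z_0^{e_0},\dots,z_m^{e_0}), & F(z)&=x\,g(z)^2-f(z)^2 .
\end{align*}
The forms $f$ and $g$ have degree $e$. The form $F$ is nonzero because $x$ is not a square. Equation \eqref{main} now reads
\begin{equation}\label{eqN}
N(f(z),a,b,c)=x\,g(z)^2 .
\end{equation}

Let $Z$ be the hypersurface \eqref{eqN} in the weighted projective space $\P(1,\dots,1,e,e,e)$. It is geometrically integral of dimension $m+2$, and it is rational over $K(\sqrt x)$, where $\langle y,xy\rangle$ is hyperbolic. The open set $U\subset Z$ where $F(z)\ne0$ is smooth, and is fibred in affine quadrics over an open subset of $\P^m$. Let $Y\to Z$ be a projective desingularization which is an isomorphism over $U$. Properties (i) to (iii) of Theorem A do not depend on the smooth projective model.

Let $E$ be a field over which $N$ is anisotropic. The locus $z=0$ in $Z$ is the conic $q=0$, which has no $E$-point. So there is a map
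$$z:Y(E)\to\P^m(E),$$
and \eqref{eqN} is soluble over $E$ above each point of its image.

\subsection{Solubility of a fibre}

For $E$ critical and $z\in E^{m+1}\setminus\{0\}$, put
$$\delta_v(z)=v(\bff(z))-e_0\,v(z).$$
This depends only on the class of $z$ in $\P^m(E)$.

\begin{lem}\label{fibre}
Let $E$ be critical and $z\in E^{m+1}\setminus\{0\}$.

{\rm (i)} If \eqref{eqN} has a solution $(a,b,c)\in E^3$, then $\delta_v(z)>0$.

{\rm (ii)} If $\delta_v(z)\ge 2eh$, then $F(z)\in xE^{\times2}$.
\end{lem}

\begin{proof}
We may assume $v(z)=0$. Lemma \ref{bounds} gives $eh\le v(g(z))\le(2e-1)h$.

(i) By the same lemma, $2v(f(z))\ge v(xg(z)^2)\ge 2eh$. Hence $v(f(z))>(e_1-1)h$, which forces $v(\bff(z))>0$.

(ii) Here $v(f(z)^2)\ge4eh>v(xg(z)^2)$. So $F(z)/(xg(z)^2)$ is a unit with residue $1$, hence a square.
\end{proof}

\begin{cor}\label{global}
Let $K'/K$ be a finite extension over which $N$ is anisotropic, and let $z\in\P^m(K')$. Suppose that $\delta_v(z)\ge2eh$ for every $v\in\Omega_{K'}$ such that $K'_v$ is critical. Then $U$ has a $K'$-point above $z$.
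\end{cor}

\begin{proof}
By (LG) and Lemma \ref{crit}, some $K'_v$ is critical, so $F(z)\ne0$ by Lemma \ref{fibre}(ii). The form $q\perp\langle-F(z)\rangle$ is isotropic over the critical completions by that lemma. Over the other completions $q$ itself is isotropic, by Lemma \ref{crit}. So the form is isotropic over $K'$ by (LG). As $q$ is anisotropic over $K'$, it represents $F(z)$.
\end{proof}

\begin{prop}\label{local}
One has $U(K_v)\ne\emptyset$ for every $v\in\Omega_K$.
\end{prop}

\begin{proof}
If $K_v$ is not critical, then $q$ is isotropic and represents everything. Suppose $K_v$ is critical. If $v(x)\ge h/2$, take $z\in W_0(k)$. Otherwise $v(y)\ge h/2$, and we take $z\in W_1(k)$. In both cases $\delta_v(z)\ge4eh$, and Lemma \ref{fibre}(ii) applies.
\end{proof}

\section{Rational points and chains of rational curves}

\subsection{From a point to a chain}

For coprime integers $\alpha,\beta\ge0$, let $v_{\alpha,\beta}$ be the monomial valuation of $k((x,y))$ with $v(x)=\alpha$ and $v(y)=\beta$. Its completion is critical. Indeed, put $u=x^\beta y^{-\alpha}$ and choose a monomial $\pi$ of valuation $1$. Then $u$ and $\pi$ generate the group of monomials, so $N\simeq\langle1,u\rangle\perp\pi\langle1,u\rangle$. The residue field is $k(u)$, $k((x))$ or $k((y))$, and in each case the class of $u$ is not a square.

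\begin{lem}\label{newton}
Let $z\in\P^m(k((x,y)))$ satisfy $\delta_v(z)>0$ for all $v=v_{\alpha,\beta}$. Let $w_1\in\P^m(k)$ be obtained by specializing $z$ at $y=0$ and then at $x=0$. Then $w_1\in W_1$, and $w_0\sim w_1$ for some $w_0\in W_0(k)$.
\end{lem}

\begin{proof}
Represent $z$ by a series $\sum z_{ij}x^iy^j$ with $z_{ij}\in k^{m+1}$ and $i,j\ge0$. Its Newton polygon is the convex hull of the quadrants $(i,j)+{\mathbb R}_{\ge0}^2$ with $z_{ij}\ne0$. List the vertices by increasing $i$, and let $c_0,\dots,c_s$ be the corresponding coefficients.

At $v_{1,0}$ the element $y$ is a unit. So $\delta_v(z)>0$ implies that the reduction of $z$ lies in $W_0(k((y)))$. This reduction specializes at $y=0$ to $[c_0]$, so $[c_0]\in W_0$. In the same way $v_{0,1}$ gives $w_1=[c_s]\in W_1$.

The $l$-th bounded edge has an inner normal $(\alpha,\beta)$ with $\alpha,\beta>0$. The terms of $z$ on this edge add up to a monomial times $\varphi_l(u)$, where $u=x^\beta y^{-\alpha}$ and $\varphi_l\in k[u]^{m+1}$ has constant coefficient $c_{l-1}$ and leading coefficient $c_l$. The reduction of $z$ at $v_{\alpha,\beta}$ is $[\varphi_l]\in\P^m(k(u))$. Since $\delta_v(z)>0$, it lies in $W$. So $\varphi_l$ defines a morphism $\P^1\to W$ sending $0$ to $[c_{l-1}]$ and $\infty$ to $[c_l]$.
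\end{proof}

\subsection{From a chain to a point}

Let $\varphi_1,\dots,\varphi_s$ be a chain in $W$, with $s\ge1$. Write $\varphi_j$ as a vector of polynomials without common factor, of maximal degree $d_j\ge0$. Let $c_j\in k^{m+1}$ be its coefficient of degree $d_j$, and put $c_0=\varphi_1(0)$. After scaling, $\varphi_j(0)=c_{j-1}$ for all $j$. For nonzero elements $u_1,\dots,u_s$ of a field $E\supset k$, put
\begin{equation}\label{zchain}
\mu_0=1,\qquad\mu_j=\mu_{j-1}u_j^{d_j},\qquad
z=c_0+\sum_{j=1}^s\mu_{j-1}\big(\varphi_j(u_j)-c_{j-1}\big).
\end{equation}

Let $v$ be a valuation of $E$ which is trivial on $k$, and let $\gamma>0$. Say that $z$ is {\it $\gamma$-close} to a nonzero vector $z'$ if $v(z-z')\ge v(z')+\gamma$. In that case $v(z)=v(z')$, and $v(p(z))\ge e_0v(z)+\gamma$ for each form $p$ over $k$ of degree $e_0$ which vanishes at $z'$.

\begin{lem}\label{lift}
Suppose that $v(u_{j+1})-v(u_j)\ge2\gamma$ for all $j$. Then the vector \eqref{zchain} is $\gamma$-close to a vector representing a point of $W(E)$. If $v(u_1)\ge\gamma$, it is $\gamma$-close to $c_0$. If $v(u_s)\le-\gamma$, it is $\gamma$-close to $\mu_sc_s$.
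\end{lem}

\begin{proof}
Start from $1$ and multiply successively $d_1$ times by $u_1$, then $d_2$ times by $u_2$, and so on. The vector $z$ is a linear combination, with coefficients in $k^{m+1}$, of this sequence of monomials. The terms from $\mu_{j-1}$ to $\mu_j$ inclusive add up to $z_{(j)}=\mu_{j-1}\varphi_j(u_j)$. The entries of $\varphi_j$ have no common zero and $c_j\ne0$, so
$$v(z_{(j)})=\min\big(v(\mu_{j-1}),v(\mu_j)\big).$$
In particular $z_{(j)}$ is nonzero and represents a point of $W(E)$.

Let $j$ be the least index with $v(u_j)>-\gamma$, or $j=s$ if there is none. Then $v(u_i)\le-\gamma$ for $i<j$, and $v(u_i)\ge\gamma$ for $i>j$. Each monomial before $\mu_{j-1}$ therefore has valuation at least $v(\mu_{j-1})+\gamma$. Each monomial after $\mu_j$ has valuation at least $v(\mu_j)+\gamma$. So $z$ is $\gamma$-close to $z_{(j)}$.

If $v(u_1)\ge\gamma$, each step in the sequence raises the valuation by at least $\gamma$. If $v(u_s)\le-\gamma$, each step lowers it by at least $\gamma$. This gives the last two assertions.
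\end{proof}

\begin{theo}\label{criterion}
The following conditions are equivalent.

{\rm (i)} $U(K)\neq\emptyset$.

{\rm (ii)} $Y(K)\neq\emptyset$.

{\rm (iii)} There are $w_0\in W_0(k)$ and $w_1\in W_1(k)$ with $w_0\sim w_1$ in $W$.
\end{theo}

\begin{proof}
Clearly (i) implies (ii). By \eqref{incl} and Lemmas \ref{fibre}(i) and \ref{newton}, (ii) implies (iii).

Assume (iii), and take a chain $\varphi_1,\dots,\varphi_s$ from $w_0$ to $w_1$. Fix an integer $\nu\ge1$. Define $z\in k(x,y)^{m+1}$ by \eqref{zchain} with
\begin{equation}\label{uj}
u_j=\big(x^{s+j}\,y^{j-2s-1}\big)^{4e\nu}.
\end{equation}
Let $K_v$ be a critical completion, and put $\gamma=2e\nu h$. We check that $\delta_v(z)\ge2eh$, one part of $\bff$ at a time.

We have $v(u_{j+1})-v(u_j)=2\gamma$. By Lemma \ref{lift}, $z\neq0$ and $v(\bp(z))-e_0v(z)\ge\gamma$.

Consider $y^{8e}\bp_0(z)$. If $v(y)\ge h/4$, then $v(y^{8e})\ge2eh$, which is enough. If $v(y)<h/4$, then
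$$v(u_1)=4e\nu\big((s+1)h-(3s+1)v(y)\big)\ge e\nu(s+3)h\ge\gamma .$$
So $z$ is $\gamma$-close to $c_0$, at which $\bp_0$ vanishes.

Consider $x^{8e}\bp_1(z)$. If $v(x)\ge h/4$, then $v(x^{8e})\ge 2eh$. If $v(x)<h/4$, then
$$v(u_s)=4e\nu\big((3s+1)v(x)-(s+1)h\big)\le-\gamma .$$
So $z$ is $\gamma$-close to $\mu_sc_s$, at which $\bp_1$ vanishes.

Corollary \ref{global} now gives a $K$-point of $U$ above $z$.
\end{proof}

\subsection{Zero-cycles of degree one}

For zero-cycles, a curve of any genus can replace the chain.

\begin{prop}\label{index}
Suppose that some irreducible closed subset of $W$ meets both $W_0$ and $W_1$. Then $U$ has a point over an extension of $K$ of odd degree. As it also has one over $K(\sqrt x)$, it has a zero-cycle of degree $1$.
\end{prop}

\begin{proof}
By Theorem \ref{criterion} we may assume $W_0\cap W_1=\emptyset$. There are a smooth connected projective curve $B$, a morphism $B\to W$, and points $b_0\neq b_1$ of $B$ mapping to $W_0$ and $W_1$. The group $\operatorname{Pic}^0(B)$ is $2$-divisible, so there is $u\in k(B)^\times$ with
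$$\operatorname{div}(u)=b_0-b_1+2D .$$
We may assume that the support of $D$ avoids $b_0$ and $b_1$. The degree of $u$ is then odd. Embed $k(u)$ in $K$ by $u\mapsto(x/y)^{4e+1}$. The algebra $K\otimes_{k(u)}k(B)$ has a factor $K'$ of odd degree over $K$. By Springer's theorem $N$ is anisotropic over $K'$. Let $z\in W(K')$ be the image of the generic point of $B$.

We check the hypothesis of Corollary \ref{global}. Let $K'_v$ be critical. We have $\bp(z)=0$. For $y^{8e}\bp_0(z)$ we may assume $v(y)<h/4$. Then
$$v(u)=(4e+1)(h-2v(y))>2eh .$$
So the restriction of $v$ to $k(B)$ is centred at a zero $b$ of $u$. If $b\ne b_0$, then $u$ has even order at $b$ and is a square in $K'_v$. Then $x/y$ is a square as well, which is impossible because $N$ is anisotropic. Hence $b=b_0$. At this point $u$ is a uniformizer and $\bp_0$ vanishes, so $v(\bp_0(z))-e_0v(z)\ge v(u)>2eh$. The part $x^{8e}\bp_1(z)$ is treated in the same way, with $1/u$ and $b_1$.
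\end{proof}

\begin{ex}
Let $W$ be a smooth plane cubic, and let $W_0$ and $W_1$ be two distinct points. Then $Y$ is a geometrically rational fourfold with points over all $K_v$, with a zero-cycle of degree $1$, and with no $K$-point.
\end{ex}

\section{Weak approximation and $R$-equivalence}

In this section $W_0=\{w_0\}$ is a point and $W_1=W$, with $\bp_1=\bp$. Then $Y(K)\ne\emptyset$.

The field $L=K_{v_0}$ is critical, with $v_0(x)=0$ and $v_0(y)=h=1$. For $w\in W(k)$, represented by a vector in $k^{m+1}$, we have $\delta_{v_0}(w)\ge8e$. By Lemma \ref{fibre}(ii) there is a point
$$M_w=\big(w,\sqrt{F(w)/x},\,0,\,0\big)\in U(L).$$
We choose the square root whose quotient by $g(w)$ has residue $1$.

\begin{theo}\label{approx}
For $w\in W(k)$ the following conditions are equivalent.

{\rm (i)} $w_0\sim w$ in $W$.

{\rm (ii)} $M_w$ lies in the closure of $Y(K)$ in $Y(L)$.

{\rm (iii)} $M_w$ is $R$-equivalent to $M_{w_0}$ on $Y_L$.
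\end{theo}

\begin{proof}
(i) $\Rightarrow$ (ii). Let $z^{(\nu)}\in\P^m(K)$ be the point built from a chain from $w_0$ to $w$ with the exponents \eqref{uj}. The proof of Theorem \ref{criterion} shows that at $v_0$ it is $2e\nu$-close to a vector representing $w$. So $z^{(\nu)}$ tends to $w$. The map $U\to\P^m$ is smooth, so there are $L$-points of $U$ above $z^{(\nu)}$ which tend to $M_w$. The fibre above $z^{(\nu)}$ is a smooth quadric with a $K$-point. Its $K$-points are therefore dense in its $L$-points, and (ii) follows.

\smallskip

(ii) $\Rightarrow$ (i). If a $K$-point is close enough to $M_w$, its image $z$ specializes to $w$ at $y=0$. Apply Lemmas \ref{fibre}(i) and \ref{newton}.

\smallskip

(i) $\Rightarrow$ (iii). Define $z(T)\in L[T]^{m+1}$ by \eqref{zchain} with $u_j=(xy)^{4ej}T$. Its constant and leading coefficients represent $w_0$ and $w$.

Let $v\in\Omega_{L(T)}$ be such that $N$ is anisotropic over $E=L(T)_v$. Let $\mathfrak m$ be the maximal ideal of $k((x))[[y]]$. The group $1+\mathfrak m$ is divisible, so $v$ vanishes on it, and $v\ge0$ on $\mathfrak m$. Applying this to $\xi^ny$ for $\xi\in k((x))^\times$ and all $n\in\Z$, we find that $v$ is trivial on $k((x))$. If $v(y)>0$, then $E$ is critical. If $v(y)=0$, then $v$ is trivial on $L$, and its residue field $L'$ is finite over $L$. In that case we replace $v$ by its composite with the complete $y$-adic valuation of $L'$. This composite is henselian and makes $E$ critical.

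In both cases $v(y)=h$. Lemma \ref{lift} with $\gamma=2eh$ gives $\delta_v(z(T))\ge2eh$, so $F(z(T))\in xE^{\times2}$. By (LG) for $L(T)$, the form $q$ represents $F(z(T))$ over $L(T)$. We obtain a morphism $\psi:\P^1_L\to Y$ with $z(\psi(0))=w_0$ and $z(\psi(\infty))=w$.

As $F(w_0)$ and $F(w)$ are nonzero, $\psi(0)$ and $\psi(\infty)$ lie in the same fibres of $U$ as $M_{w_0}$ and $M_w$. Any two $L$-points of such a fibre are $R$-equivalent on $Y_L$. Indeed, projection from a general third $L$-point identifies an open set containing both with an open subset of $\A^2_L$. This proves (iii).

\smallskip

(iii) $\Rightarrow$ (i). Let $v$ now be the rank two valuation of $L$, with value group $\Z v(x)\oplus\Z v(y)$ and residue field $k$. It makes $L$ critical. By Lemma \ref{fibre}(i), reduction of $z$ defines a map $\operatorname{sp}:Y(L)\to W(k)$, and $\operatorname{sp}(M_w)=w$. It is enough to show that $\operatorname{sp}(\psi(0))\sim\operatorname{sp}(\psi(\infty))$ for every morphism $\psi:\P^1_L\to Y$.

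Write $z\circ\psi=\sum_{i=0}^n\zeta_iT^i$ with $\zeta_i\in L^{m+1}$, where $\zeta_0$ and $\zeta_n$ represent $z(\psi(0))$ and $z(\psi(\infty))$. For $\rho\in\Q v(x)\oplus\Q v(y)$, let $v_\rho$ be the Gauss valuation of $L(T)$ with $v_\rho(T)=\rho$. Each element of $L[T]$ has an initial form for $v_\rho$ in $k[x^{\pm1},y^{\pm1},T]$. Since $N$ is anisotropic over $k(x,y,T)$, the initial forms of the terms of $N(\xi)$ cannot cancel. So $v_\rho(N(\xi))$ is always the least valuation of a term. This property passes to the henselization, which is an immediate extension. The henselization is therefore critical. By Lemma \ref{fibre}(i), $\bp$ vanishes at the initial form of the vector $z\circ\psi$.

Consider the lower convex hull of the points $(i,v(\zeta_i))$, and let $-\rho$ be the slope of an edge. The exponents which occur in the initial form of $z\circ\psi$ for $v_\rho$ are collinear. So this initial form is a monomial times $\varphi(u)$, where $u$ is a monomial of positive degree in $T$ and $\varphi\in k[u]^{m+1}$. The extreme coefficients of $\varphi$ represent the reductions of the $\zeta_i$ at the two ends of the edge. Thus $\varphi:\P^1\to W$ joins these two reductions. Running through the edges gives the required chain.
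\end{proof}

\section{Smooth hypersurfaces}\label{hyp}

We return to arbitrary $W_0$ and $W_1$. Introduce three blocks $\mathbf a,\mathbf b,\mathbf c$ of $e^2$ variables each, and put
$$H_0=N\big(f(z),N_e(\mathbf a),N_e(\mathbf b),N_e(\mathbf c)\big)-x\,g(z)^2 .$$
This is a form of degree $2e$ in $n_0=3e^2+m+1<4e^2$ variables, which we also call $\xi_1,\dots,\xi_{n_0}$.

Let $l\ge2$ be a power of $2$ and let $d=2el$. Introduce further variables $\eta=(\eta_i)$, divided into $l^2-1$ blocks $\eta^{(2)},\dots,\eta^{(l^2)}$ of $4e^2$ variables each. Put
$$H_1=N_l\big(H_0,N_{2e}(\eta^{(2)}),\dots,N_{2e}(\eta^{(l^2)})\big),\qquad
\Phi=\sum_{i=1}^{n_0}\eta_i\,\xi_i^{d-1}+\sum_i\eta_i^d .$$
For an integer $\nu$, let $X$ be the projective hypersurface
$$H_1+(xy)^\nu\,\Phi=0 .$$
It is defined by a form of degree $d$ in $d^2-(e^2-m-1)$ variables. This number exceeds $d$.

\begin{prop}\label{fano}
Let $\nu$ be large enough.

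{\rm (i)} The hypersurface $X$ is smooth, hence Fano. If the coefficients of $\bp,\bp_0,\bp_1$ are polynomials in a parameter $\lambda$, one value of $\nu$ serves for all $\lambda\in k$.

{\rm (ii)} Let $E$ be a finite extension of $K$ or a completion $K_v$. If $U(E)\ne\emptyset$, then $X(E)\ne\emptyset$.

{\rm (iii)} If $X(K)\ne\emptyset$, then $U(K)\ne\emptyset$.
\end{prop}

\begin{proof}
(i) The form $\Phi$ is a sum of nonsingular forms in disjoint sets of one or two variables, so it is nonsingular. The discriminant of $H_1+T\Phi$ is a polynomial in $T$ over $k[\lambda,x,y]$. Its leading coefficient is the discriminant of $\Phi$, a nonzero constant. Let $\nu$ exceed the degree in $x$ of all its coefficients. After the substitution $T=(xy)^\nu$, the leading term has larger degree in $x$ than all the others. The discriminant is then nonzero for every $\lambda\in k$.

(ii) Let $(z,a,b,c)$ be a solution of \eqref{eqN} with $z\ne0$. As $N_e$ takes every value over $E$, we can write $a=N_e(\mathbf a)$, $b=N_e(\mathbf b)$ and $c=N_e(\mathbf c)$. Take $\eta=0$. Then $H_0$, $H_1$ and $\Phi$ all vanish.

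(iii) We may assume $\nu\ge2d$. Take a $K$-point of $X$ and a valuation $v=v_{\alpha,\beta}$. Scale the coordinates so that their least valuation is $0$. Then $v(H_1)\ge\nu h$. By Lemma \ref{bounds}, each argument of $N_l$ has valuation at least $(\nu-l+1)h/l\ge2eh$. Applying the lemma to $N_{2e}$ gives $v(\eta)>0$.

We also have $v(H_0)\ge2eh$ and $v(xg(z)^2)\ge2eh$. So each of the four terms of $N(f(z),N_e(\mathbf a),N_e(\mathbf b),N_e(\mathbf c))$ has valuation at least $2eh$. It follows that $v(N_e(\mathbf a))\ge(e-\frac12)h$, whence $v(\mathbf a)>0$, and likewise $v(\mathbf b)>0$ and $v(\mathbf c)>0$. Therefore $v(z)=0$. Finally $v(f(z))\ge eh$, so $\delta_v(z)>0$.

This holds for all $v_{\alpha,\beta}$. Lemma \ref{newton} and Theorem \ref{criterion} give $U(K)\neq\emptyset$.
\end{proof}

\section{Orbits and undecidability}\label{undec}

\subsection{Orbits as classes of chains}

Let $\mathcal E$ be the elliptic curve $\sigma^2=\tau^3+1$ over $\Q$. Put $A=\mathcal E^r$, and let $\pi:A\to(\P^1)^r$ be the finite surjective morphism given by $\tau$ on each factor. Fix an embedding $A\subset\P(V)$ over $\Q$.

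Let $G\subset\PGL_2(\Q)^r$ be the group generated by a finite set $\Sigma$ containing $1$. Put
$$\Gamma=\{(a,a')\in A\times A:\ \pi(a')\in\Sigma\cdot\pi(a)\}.$$
Let $W_G\subset\P(V\oplus V)$ be the union of the lines joining $(a:0)$ to $(0:a')$, for $(a,a')\in\Gamma$. It is the image of a $\P^1$-bundle over $\Gamma$. So it is a closed subset of dimension $r+1$, defined over $\Q$. We identify $A$ with the subset of points $(a:0)$.

\begin{lem}\label{orbit}
Two points $a,a'\in A(k)$ satisfy $a\sim a'$ in $W_G$ if and only if $\pi(a')\in G\cdot\pi(a)$.
\end{lem}

\begin{proof}
If $\pi(a')\in\Sigma\cdot\pi(a)$, then $(a,a')$ and $(a',a')$ lie in $\Gamma$. So $(a:0)\sim(0:a')\sim(a':0)$. Since $\pi$ is surjective and $\Sigma$ generates $G$, the condition is sufficient.

Conversely, attach to a point $(\xi:\xi')$ of $W_G$ the orbit $G\cdot\pi([\xi])$ if $\xi\ne0$, and the orbit $G\cdot\pi([\xi'])$ if $\xi'\ne0$. The two definitions agree when both apply. A morphism $\P^1\to W_G$ is given by two vectors $\xi,\xi'$ of binary forms, with no zero common to both. If $\xi$ is not identically zero, it defines a map $\P^1\to A$. This map is constant, because $A$ is an abelian variety. The same holds for $\xi'$. If neither vector is identically zero, the two constants form a point of $\Gamma$. The attached orbit is therefore the same at all points of $\P^1$, and so it is constant along any chain.
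\end{proof}

\subsection{Proof of Theorem A}

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is $\Pi\in\Z[T_1,\dots,T_r]$ such that $S$ is the set of first coordinates of the zeros of $\Pi$ in $\Z^r$. Let $D\subset(\P^1)^r$ be the closure of the affine zero set of $\Pi$. Let $G=\Z^r$ act by translations, and take $W=W_G$.

Let $a_0\in A(\Q)$ lie above $(0,\dots,0)$. Let $O$ be the origin of $A$, which lies above $(\infty,\dots,\infty)$. For $\lambda\in k$ put
$$W_0=\{a_0\},\qquad W_1(\lambda)=\{O\}\cup\{a\in A:\ \pi(a)\in D,\ \pi_1(a)=\lambda\},$$
where $\pi_1$ is the first coordinate of $\pi$. The sets $W_1(\lambda)$ are nonempty, and they are the fibres of a closed subset of $\A^1\times\P(V\oplus V)$ defined over $\Q$. We may thus choose $\bp$ and $\bp_0$ with coefficients in $\Z$, and $\bp_1$ with coefficients in $\Z[\lambda]$. The construction of \S\ref{varieties} gives a form $F_\lambda$ over $\Z[\lambda,x,y]$, and varieties $U_\lambda\subset Y_\lambda$.

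Property (i) is Proposition \ref{local}. Property (ii) is Proposition \ref{index}, since the irreducible set $A$ meets $W_0$ and $W_1(\lambda)$. By Theorem \ref{criterion} and Lemma \ref{orbit}, $Y_\lambda(K)$ is nonempty if and only if $W_1(\lambda)$ contains a point above $\Z^r$. This means exactly that $\lambda\in S$, which is (iii).

Proposition \ref{fano} transfers the three properties to the hypersurfaces $X_\lambda$, for every power $d\ge4e$ of $2$, with $c_S=e^2-m-1$. \qed

\begin{rema}
Take $K=k((t))(T)$, with the coordinates of the introduction. For any form over $\Z[\lambda,x,y]$, the integers $\lambda$ at which it has a nontrivial zero form a recursively enumerable set. Indeed, the existence of a zero of given degree in $T$ is decidable, by the Ax--Kochen--Ershov theorem for $k((t))$. So Theorem A realizes every subset of $\Z$ that can occur.
\end{rema}

\subsection{Proof of Theorem B}

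Let $\Lambda\subset\PGL_2(\Z)$ be a free subgroup of rank $2$. By Mihailova's theorem \cite[Ch.~IV, \S4]{LS}, there is a finitely generated subgroup $G\subset\Lambda\times\Lambda$ such that no algorithm decides whether an element of $\Lambda\times\Lambda$ belongs to $G$. Here $r=2$, so $W_G$ has dimension $3$.

The secant variety of $W_G$ has dimension at most $7$. A general linear projection over $\Q$ therefore maps $W_G$ finitely and bijectively onto a closed subset $W\subset\P^7$. In characteristic zero such a morphism is birational on each irreducible curve. So every morphism $\P^1\to W$ lifts to $W_G$, and the relation $\sim$ is the same on $W$ as on $W_G$.

Let $\theta$ be a cube root of $2$. No nontrivial element of $\PGL_2(\Q)$ fixes $\theta$. Take a computable enumeration $g_0=1,g_1,g_2,\dots$ of $\Lambda\times\Lambda$. For each $n$, compute a point of $A(\overline\Q)$ above $g_n\cdot(\theta,\theta)$, and let $w_n$ be its image in $W$. By Lemma \ref{orbit},
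$$w_0\sim w_n\iff g_n\in G .$$
Let $Y$ be the variety attached to $(W,\{w_0\},W)$. It is defined over $\overline\Q(x,y)$ and has dimension $7+2=9$. Put $M_n=M_{w_n}$. By Theorem \ref{approx}, each of the two questions of Theorem B has a positive answer if and only if $g_n\in G$. \qed

\begin{rema}\label{nine}
Apply Theorem \ref{criterion} and Propositions \ref{local} and \ref{index} to the triples $(W,\{w_0\},\{w_n\})$. This gives a computable sequence of equations \eqref{main} over $\P^7$, of fixed degree, with points over all completions and a zero-cycle of degree $1$. The $n$-th has a $K$-point if and only if $g_n\in G$. Hence the Hasse principle is undecidable for geometrically rational varieties of dimension $9$.
\end{rema}

\end{document}
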